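\documentclass[11pt]{amsart}

\usepackage{amssymb,mathtools,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\renewcommand\H{\mathbb H}
\newcommand\1{\mathbf 1}
\newcommand\eps{\varepsilon}

\title{Planar non-coexistence and the four-state Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the four-state Potts model has no first-order phase transition on any doubly periodic planar graph, for any periodic ferromagnetic couplings: the free and wired random-cluster measures with cluster weight $q=4$ always coincide. This is the largest value of $q$ for which the transition is predicted to be continuous, and the statement was previously known only for integrable weights. We also prove it for $1\leq q\leq 2$, where periodicity can be relaxed to unimodularity and amenability. The range $2<q<4$ remains open.

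Both proofs combine a two-coloring by independent coins with a non-coexistence theorem that needs no rotation or reflection symmetry. For $q\leq 2$ we color the clusters and apply a theorem of Glazman, Harel and Zelesko. For $q=4$ we color the interfaces and prove a new non-coexistence theorem, in which a Lee--Yang property takes the place of positive association.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Potts model is the basic example of a spin system in which the order of the phase transition depends on the number $q$ of states. Baxter~\cite{Bax73} computed that, on the square lattice, the latent heat vanishes for $q\leq 4$ and is positive for $q>4$. Both predictions are now theorems about the random-cluster model, which makes sense for every real $q\geq 1$. Continuity is due to Duminil-Copin, Sidoravicius and Tassion~\cite{DST17}, and discontinuity to Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion~\cite{DGHMT21}. Other proofs were found in~\cite{GL25,RS20}, and the results were transferred to isoradial graphs in~\cite{DLM18}.

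The threshold $q=4$ is expected to be the same on all planar lattices, but the proofs of continuity depend on special features of the graph. The parafermionic observable and the star--triangle transformation require isoradial weights. The percolation argument of Glazman and Lammers~\cite{GL25} uses the translation that takes $\Z^2$ to its dual. The case $q=1$ is trivial, and $q=2$ is known in great generality~\cite{Rao20}. For $2<q\leq4$, to our knowledge, a first-order transition has not been excluded on any lattice that does not reduce to an isoradial one. The homogeneous model on the kagome lattice, whose critical point is not known explicitly, is an example.

Recently, Glazman, Harel and Zelesko~\cite{GHZ25} removed all symmetry assumptions from the non-coexistence theorems of Zhang and Sheffield~\cite{She05} for site percolation at density at most $1/2$. In place of a symmetry, they run through a family of events and stop where a probability crosses a threshold. Their theorem can therefore be applied to conditional measures. They do so for the loop $\mathrm O(n)$ model, after coloring its loops with independent coins.

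In this work we exclude first-order transitions on general planar graphs. A coin of bias at most $1/2$ splits the weight of a cluster as $q=1+(q-1)$ when $q\leq 2$, and their theorem then gives Theorem~\ref{thm:small-q}. Our main result, Theorem~\ref{thm:four}, concerns $q=4$, where a fair coin splits the weight $\sqrt q=2$ of an interface. This case needs a different ingredient, namely a Lee--Yang theorem for the colored interfaces.

\subsection{The random-cluster model with $q\leq2$}

Let $G=(V,E)$ be an infinite, connected, locally finite graph with edge weights $v\colon E\to(0,\infty)$, and let $q\geq1$. For a finite set $D\subset V$, write $E_D$ for the set of edges with both endpoints in $D$, and $\partial D$ for the set of vertices of $D$ with a neighbor outside $D$. The \emph{free} and \emph{wired} measures on $\{0,1\}^{E_D}$ are
\[
\phi^i_D(\omega)\propto q^{k^i(\omega)}\prod_{e\in E_D}v_e^{\omega_e},\qquad i=0,1.
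\]
Here $k^0(\omega)$ is the number of open clusters and $k^1(\omega)$ is the number of those that avoid $\partial D$. As $D\uparrow V$, the measures converge to limits $\phi^0$ and $\phi^1$. A first-order transition occurs at $v$ when $\phi^0\neq\phi^1$.

A \emph{planar lattice} is a connected graph, drawn in $\R^2$ without crossings and invariant under $\Z^2$, such that each bounded set meets finitely many edges. Weights on it are \emph{periodic} if they are invariant under $\Z^2$. We refer to~\cite{AL07,GHZ25} for the notions of unimodularity and invariant amenability.

\begin{theorem}\label{thm:small-q}
Let $1\leq q\leq 2$. Let $G$ be either a planar lattice with periodic weights, or an invariantly amenable unimodular random planar graph with finite expected degree and constant weights. Then $\phi^0=\phi^1$, almost surely.
\end{theorem}

This is a short consequence of~\cite{GHZ25}. For $q=2$, the link between uniqueness and the absence of percolation of spins goes back to~\cite{CNPR76}.

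\subsection{The four-state Potts model}

\begin{theorem}\label{thm:four}
Let $q=4$. On every planar lattice and for all periodic weights, $\phi^0=\phi^1$.
\end{theorem}

The lattice need not have any symmetry besides translations, and we use no information on the location of the critical point. Given periodic couplings $J_e>0$, the four-state Potts model gives a configuration $\sigma\in\{1,2,3,4\}^V$ the formal weight $\exp(\beta\sum_{xy\in E}J_{xy}\1_{\sigma_x=\sigma_y})$.

\begin{corollary}\label{cor:potts}
For the four-state Potts model on a planar lattice with periodic couplings, the free energy is continuously differentiable in $\beta>0$. At every $\beta$, the free Gibbs state is the average of the four monochromatic states. If the free state has no long-range order, then it is the only Gibbs state.
\end{corollary}

Thus there is no latent heat, and an ordered phase never coexists with a disordered one. For the homogeneous model on a lattice with the symmetries of $\Z^2$, Theorem~\ref{thm:four} also excludes the discontinuous case in the classification of Duminil-Copin and Tassion~\cite{DT20}.

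We mention two things that are not proved here. First, we do not treat $2<q<4$, and in particular the three-state model. Second, on lattices without symmetries we do not show that the magnetization vanishes at $\beta_c$. By Theorem~\ref{thm:four}, this is now equivalent to the absence of percolation for the free measure at criticality.

The Lee--Yang theorem that we use (Lemma~\ref{lem:LY}) is a form of the results of Asano~\cite{Asa70} and of Suzuki and Fisher~\cite{SF71} for the Heisenberg model. Its proof uses standard closure properties of polynomials without zeros in a half-plane~\cite{LS81,COSW04,BB09}. It is also classical that the location of zeros constrains correlations; see for instance~\cite{BBL09}. What is new here is the use of this property to exclude infinite interfaces and phase coexistence. For non-coexistence without positive association in half-planes, see~\cite{KK26}.

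\subsection{Sketch of the proof of Theorem~\ref{thm:four}}

Suppose that $\phi^0\neq\phi^1$. We tune the weights on large tori so that the limit $\nu$ has an edge probability halfway between those of $\phi^0$ and $\phi^1$. If open and dual infinite clusters do not coexist under $\nu$, then $\nu=\frac12(\phi^0+\phi^1)$. Distant edges are then correlated, although no interface passes by both of them.

This is impossible. Cut the interfaces at two distant edges and attach a variable to each of the eight ends. The generating polynomial of the colorings has no zeros when all variables have positive real part. If no interface joins the two edges, this forces the polynomial to factorize, and the edges are independent.

It remains to prove non-coexistence (Proposition~\ref{prop:noncoex}). The theorem of~\cite{GHZ25} does not apply directly. We have no comparison between open and dual edges, and we do not know that $\nu$ stays positively associated when conditioned on coexistence. We argue with the interfaces instead. By planarity, coexistence produces exactly one bi-infinite interface. It visits three distant boxes in one of two cyclic orders. We move the boxes step by step and stop when the two orders are equally likely. This is the analogue of the splitting step in~\cite{GHZ25}; see also~\cite{Tas16,DRT19}. Finally, the Lee--Yang property shows that the two orders cannot be equally likely.

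\section{Coloring the clusters: proof of Theorem~\ref{thm:small-q}}\label{sec:clusters}

For an edge $e$, let $A_e$ be the event that its endpoints are joined by an open path that does not use $e$. We call a measure $\nu$ on $\{0,1\}^E$ \emph{Gibbs} if, for every $e$,
\begin{equation}\label{eq:gibbs}
\nu\big(\omega_e=1\mid \omega|_{E\setminus\{e\}}\big)=\frac{v_e}{1+v_e}\,\1_{A_e}+\frac{v_e}{q+v_e}\,\1_{A_e^c}.
\end{equation}
A measure has \emph{finite energy} if such conditional probabilities are bounded away from $0$ and $1$. We write $\preceq$ for stochastic domination, and $\phi^i_{\lambda}$ for the measures with weights $\lambda v$. We use the following standard facts; see~\cite[Chapter~4]{Gri06}, whose proofs apply to the graphs considered here.

\begin{enumerate}[label=(P\arabic*),ref=(P\arabic*)]
\item\label{P:order} The measures $\phi^0$ and $\phi^1$ are invariant and positively associated, and $\phi^0$ is Gibbs. Every Gibbs measure $\nu$ satisfies $\phi^0_D\preceq\phi^0\preceq\nu\preceq\phi^1\preceq\phi^1_D$. In particular, $\phi^0=\phi^1$ as soon as each edge has the same probability under both.
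\item\label{P:BK} On the graphs of Theorem~\ref{thm:small-q}, an invariant measure with finite energy has at most one infinite open cluster, almost surely~\cite{BK89,AL07}. Consequently, $\phi^1$ is Gibbs as well. On a planar lattice, there is also at most one infinite dual cluster.
\item\label{P:convex} On a planar lattice, $\phi^1_{\lambda}\preceq\phi^0_{\lambda'}$ whenever $\lambda<\lambda'$. Indeed, both measures increase with $\lambda$, and by convexity of the free energy they agree for all but countably many $\lambda$.
\end{enumerate}

The input from~\cite{GHZ25} concerns the divide and color models introduced in~\cite{Hag01}. It applies to planar lattices, rooted at a uniform vertex of a fundamental domain.

\begin{proposition}[{\cite[Corollary~1.2]{GHZ25}}]\label{prop:GHZ}
Let $G$ be an infinite, locally finite, invariantly amenable unimodular random planar graph. Consider an invariant random partition of its vertices into finite classes, and color each class red independently with probability $p\leq1/2$. Then every connected component of red vertices is finite, almost surely.
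\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:small-q}]
Sample $\omega$ from $\phi^0$. Color each finite cluster red with probability $(q-1)/q\leq1/2$, independently, and color all other vertices blue. Apply Proposition~\ref{prop:GHZ} to the partition made of the finite clusters and of the single vertices of the infinite cluster. It follows that the red vertices span only finite components of $G$.

Let $\Delta\subset V$ be finite. Condition on $\omega$ outside $E_\Delta$ and on the colors of $\partial\Delta$ and of $V\setminus\Delta$. By~\ref{P:BK} and finite energy, the edges outside $E_\Delta$ form at most one infinite cluster. Hence the number of infinite clusters meeting $\Delta$ does not depend on $\omega|_{E_\Delta}$. By~\eqref{eq:gibbs}, the conditional law of the remaining edges and colors is proportional to
\[
(q-1)^{\#\{\text{red clusters meeting }\Delta\}}\prod_{e\in E_\Delta}v_e^{\omega_e}
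\]
on the configurations in which every cluster is monochromatic.

Let $O$ be the set of red vertices joined to $\partial\Delta$ by a red path in $\Delta$, and set $D:=\Delta\setminus O$. Condition further on $O$ and on the edges outside $E_D$. The only information that this gives about $D$ is that $\partial D$ is blue. Summing over the colors, a cluster of $\omega|_{E_D}$ has weight $q$ if it avoids $\partial D$, and weight $1$ otherwise. So the conditional law of $\omega|_{E_D}$ is $\phi^1_D$.

Let $A$ be an increasing event that depends on the edges of $E_\Lambda$, with $\Lambda$ finite. By~\ref{P:order},
\[
\phi^0(A)\geq\phi^1(A)\cdot\P(\Lambda\subset D).
\]
The last probability tends to $1$ as $\Delta\uparrow V$, because red components are finite. Thus $\phi^1\preceq\phi^0$, and the measures are equal.
\end{proof}

\section{Coloring the interfaces: a Lee--Yang theorem}\label{sec:LY}

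From now on, $q=4$ and $G$ is a planar lattice with periodic weights.

\subsection{Interfaces and limits of tori}

We recall the loop representation~\cite{BKW76}. The medial graph has a vertex at the midpoint of each edge of $G$. It has an edge for each angle between consecutive edges at a vertex of $G$, and we call these medial edges \emph{corners}. Orient each corner counterclockwise around its vertex of $G$.

At the midpoint of $e$, label the four medial half-edges $1,2,3,4$ in cyclic order, so that $1,2$ belong to one endpoint of $e$ and $3,4$ to the other. They point alternately in and out. Join them as $(12)(34)$ if $e$ is closed, and as $(23)(41)$ if $e$ is open. This produces oriented non-crossing curves, called \emph{interfaces}. Each has an open cluster on its left and a dual cluster on its right, and is either a finite loop or bi-infinite.

On the torus $G/N\Z^2$, let $\ell(\omega)$ be the number of interfaces and define
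\[
\psi_{N,v}(\omega):=\frac1{Z_{N,v}}\,2^{\ell(\omega)}\prod_e x_e^{\omega_e},\qquad x_e:=v_e/2.
\]
A \emph{torus limit with weights $v$} is a weak limit of measures $\psi_{N_k,v_k}$, lifted to $G$, where $N_k\to\infty$ and $v_k\to v$.

\begin{lemma}\label{lem:torus}
A torus limit $\nu$ with weights $v$ is an invariant Gibbs measure. Almost surely, it has at most one bi-infinite interface. If it has none, then it does not have both an infinite open cluster and an infinite dual cluster.
\end{lemma}

\begin{proof}
Invariance is clear. Changing the state of one edge changes $\ell$ by exactly one, so $\nu$ has finite energy. Two bi-infinite interfaces would cut the plane into three regions, each containing an infinite open or dual cluster. This is excluded by~\ref{P:BK}. An open cluster and a dual cluster are separated by some interface, which cannot be a finite loop if both clusters are infinite. This proves the last two assertions.

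Fix an edge $e$ and follow the four strands that leave its midpoint. Almost surely, one of them returns. Otherwise, closing $e$ would give two bi-infinite interfaces. A returning strand joins an outgoing half-edge to an incoming one, so there are two cases.
\begin{itemize}
\item It joins $2$ to $3$, or $4$ to $1$. Then the open path on its left shows that $A_e$ occurs.
\item It joins $1$ to $2$, or $3$ to $4$. Then the dual path on its right shows that $A_e$ fails.
\end{itemize}
Suppose that such a strand stays within distance $R$ of $e$. This is a local event that does not involve $\omega_e$. On a large torus, opening $e$ then increases $\ell$ by one in the first case and decreases it by one in the second. The conditional odds that $e$ is open are thus $2x_e=v_e$ and $x_e/2=v_e/4$, respectively. Taking $k\to\infty$ and then $R\to\infty$ gives~\eqref{eq:gibbs}.
\end{proof}

\subsection{Stable functions}

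Let $\H:=\{u\in\C\colon\operatorname{Re}u>0\}$. A holomorphic function on $\H^k$ is \emph{stable} if it has no zeros there. Setting variables equal to each other preserves stability. By Hurwitz's theorem, a locally uniform limit of stable functions is either stable or identically zero.

A \emph{network} is a finite graph with vertices of degree two or four, in which some half-edges, called \emph{legs}, are left unattached. Each vertex of degree four has a weight $x>0$ and labels $1,2,3,4$ on its half-edges. A \emph{resolution} chooses at each such vertex either the pairing $(12)(34)$, with weight $1$, or the pairing $(23)(41)$, with weight $x$. It decomposes the network into loops and into arcs that join pairs of legs. With one variable $u_h$ for each leg $h$, define
\[
F(u):=\sum_{\text{resolutions}}(\text{product of the weights})\cdot2^{\#\text{loops}}\prod_{\text{arcs }hh'}(u_h+u_{h'}).
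\]
Expanding the factors $2=1+1$ and $u_h+u_{h'}$ amounts to giving each curve one of two colors. For the loops, this is the fair coloring used in~\cite{GHZ25} at $n=2$. The advantage of keeping the legs is that $F$ can be built one edge at a time.

\begin{lemma}\label{lem:LY}
For every network, the polynomial $F$ is stable.
\end{lemma}

\begin{proof}
A single vertex of degree two has $F=u_1+u_2$, which is stable. A single vertex of degree four has $F=P_0+xP_1$, where
\begin{equation}\label{eq:P}
P_0(u):=(u_1+u_2)(u_3+u_4),\qquad P_1(u):=(u_2+u_3)(u_4+u_1).
\end{equation}
Let $\Sigma:=u_1+u_2+u_3+u_4$. For $u\in\H^4$,
\[
\frac{\Sigma}{P_0}=\frac1{u_1+u_2}+\frac1{u_3+u_4}\in\H.
\]
So $P_0/\Sigma\in\H$, and in the same way $P_1/\Sigma\in\H$. Therefore $F/\Sigma\in\H$, and $F\neq0$.

Disjoint unions multiply the polynomials. It remains to check that gluing two legs $h,h'$ into an edge preserves stability. Let $\tilde F$ be obtained from $F$ by setting $u_h=u_{h'}=t$. The polynomial of the glued network is $\partial_t\tilde F|_{t=0}$. Indeed, this operation turns $(u_a+u_h)(u_{h'}+u_b)$ into $u_a+u_b$, and turns $u_h+u_{h'}$ into $2$.

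Fix the other variables in $\H$. The roots $r_j$ of $\tilde F$ as a polynomial in $t$ have non-positive real parts. Hence $\partial_t\tilde F/\tilde F=\sum_j(t-r_j)^{-1}$ has non-negative real part for $t\in\H$. By the open mapping theorem, this function of all the variables either never vanishes or vanishes identically. Letting $t\downarrow0$, we see that the glued polynomial is stable or zero. It is not zero, since it is positive when all its variables are positive.
\end{proof}

The identity that turns $u_h+u_{h'}$ into $2$ is the reason why this section is specific to $q=4$.

\section{Non-coexistence}\label{sec:noncoex}

\begin{proposition}\label{prop:noncoex}
Under any torus limit $\nu$, all interfaces are finite, almost surely.
\end{proposition}

Fix a torus limit $\nu$, write $\E$ for its expectation, and denote the bi-infinite interface by $\Gamma$ when it exists. We first turn Lemma~\ref{lem:LY} into a statement about $\nu$.

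Let $B_1,B_2,B_3$ be disjoint finite sets of corners, which we call \emph{marked}, and let $x>0$. Take variables $a=(a_1,a_2,a_3)$ and $b=(b_1,b_2,b_3)$ in $\H^3$, and write $a_c:=a_i$ and $b_c:=b_i$ for $c\in B_i$. For an interface $\gamma$, define
\begin{equation}\label{eq:w}
w(\gamma):=2+\sum_{C\neq\emptyset}x^{|C|}\prod_{c\in C}\frac{b_c+a_{c^+}}{a_c+b_c}.
\end{equation}
The sum is over sets $C$ of marked corners on $\gamma$, and $c^+$ is the element of $C$ that follows $c$ along $\gamma$. The order is cyclic, so on $\Gamma$ the last element is followed by the first. If $K$ bounds the moduli of the fractions and $\gamma$ has $k$ marked corners, then
\begin{equation}\label{eq:bound}
|w(\gamma)/2|\leq(1+Kx)^k .
\end{equation}

\begin{lemma}\label{lem:Phi}
The function $\Phi(a,b):=\E\big[\prod_\gamma w(\gamma)/2\big]$ is stable.
\end{lemma}

\begin{proof}
View the medial graph of a large torus as a network with weights $x_e$. On each marked corner $c$, insert a new vertex of weight $x$ with two legs, carrying the variables $a_c$ and $b_c$. Choose the labels so that the two resolutions are as follows.
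\begin{itemize}
\item With weight $1$, the interface passes through and the two legs are joined to each other.
\item With weight $x$, the interface is cut. Its incoming part ends at the leg $a_c$, and its outgoing part starts at the leg $b_c$.
\end{itemize}
Summing over the set of cuts, the polynomial of this network equals
\[
Z_{N,v}\cdot\prod_{c\text{ marked}}(a_c+b_c)\cdot\psi_{N,v}\Big[\prod_\gamma w(\gamma)/2\Big].
\]
So the last factor is stable, by Lemma~\ref{lem:LY}.

Consider the pieces of interfaces inside a ball of radius $R$ around the origin. Suppose that all marked corners lie on closed loops within the ball or on one single further piece. This is a local event. On it, the product of the $w(\gamma)/2$ is determined by the ball, and is the same on the torus as in the plane. Since there is at most one bi-infinite interface, the $\nu$-probability of the event tends to $1$ as $R\to\infty$. Together with~\eqref{eq:bound}, this shows that the torus expectations converge to $\Phi$ locally uniformly. As $\Phi>0$ for positive $a$ and $b$, it is stable.
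\end{proof}

We will derive a contradiction from the following computation. Set
\[
\begin{aligned}
\tau_+&:=\frac{(b_1+a_2)(b_2+a_3)(b_3+a_1)}{\prod_i(a_i+b_i)},\\
\tau_-&:=\frac{(b_1+a_3)(b_3+a_2)(b_2+a_1)}{\prod_i(a_i+b_i)}.
\end{aligned}
\]

\begin{lemma}\label{lem:hexagon}
The function $\tau_++\tau_-$ is not stable.
\end{lemma}

\begin{proof}
Write $(u_1,\dots,u_6):=(b_1,a_2,b_3,a_1,b_2,a_3)$. The numerator of $\tau_++\tau_-$ is
\[
(u_1+u_2)(u_3+u_4)(u_5+u_6)+(u_2+u_3)(u_4+u_5)(u_6+u_1).
\]
Suppose that it is stable. Divide by $u_6$, and let $u_6\to+\infty$ and $u_3\downarrow0$. The limit $u_1u_4+2u_2u_4+u_2u_5$ is then stable. But it vanishes at $u_1=1+3i$, $u_2=1-2i$, $u_4=1+2i$, $u_5=1-3i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:noncoex}]
Suppose that $\Gamma$ exists with positive probability. Let $B=B(L)$ be the set of corners in an $L\times L$ block of fundamental domains, and let $M:=|B|$. By the ergodic theorem, $|\Gamma\cap B|/M$ converges in $L^1$, as $L\to\infty$, to an invariant random variable $m\in[0,1]$. Here $m=0$ when $\Gamma$ does not exist, and $\E[m]>0$. Fix $s>0$ and set
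\[
X:=e^{sm}-1,\qquad W:=e^{-3sm/2}X^3.
\]
Let $\nu_s$ be the probability measure with density $W/\E[W]$ with respect to $\nu$. It is invariant, and $\Gamma$ exists $\nu_s$-almost surely. Put
\[
\delta:=\nu_s(\Gamma\cap B=\emptyset)+1/L,
\]
so that $\delta\to0$ as $L\to\infty$.

\smallskip
\emph{Step 1: balancing the two orders.}
The \emph{hull} of a finite set of corners is the union of the finite interfaces that meet the set and of the shortest segment of $\Gamma$ that contains all its visits to the set. It is finite. Let $B^+$ be the union of $B$ and its four translates by unit vectors. Choose $R$ such that, under both $\nu$ and $\nu_s$, the hull of $B^+$ lies within distance $R/3$ of the origin with probability at least $1-\delta$.

Call $z=(z_1,z_2,z_3)\in(\Z^2)^3$ \emph{spread} if its points are at mutual distances at least $R$. For such $z$, the hulls of the three sets $B^++z_i$ are disjoint with probability at least $1-3\delta$, under both measures.

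If $\Gamma$ meets all the sets $B_i:=B+z_i$ and their hulls are disjoint, then $\Gamma$ visits them during three disjoint time intervals. In this case, set $\eps(z):=1$ if the cyclic order of the visits is $(1,2,3)$, and $\eps(z):=-1$ if it is $(1,3,2)$. In all other cases, set $\eps(z):=0$. Then $\nu_s(\eps(z)=0)\leq6\delta$.

Let $z'$ be obtained from a spread triple $z$ by moving one point by a unit step. Suppose that the hulls of the sets $B^++z_i$ are disjoint and that $\Gamma$ meets the four translates of $B$ involved. Then $\eps(z')=\eps(z)$. Hence the means of $\eps(z)$ and $\eps(z')$ under $\nu_s$ differ by at most $14\delta$.

We can exchange $z_1$ and $z_2$ by unit steps while keeping the triple spread, and this exchange reverses the sign of $\eps$. At some step the mean therefore crosses zero. We obtain a spread triple $z=z(L)$ for which
\begin{equation}\label{eq:balance}
\nu_s(\eps(z)=\pm1)=\tfrac12+O(\delta).
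\end{equation}

\smallskip
\emph{Step 2: the limit of large boxes.}
We apply Lemma~\ref{lem:Phi} to the sets $B_i=B+z_i(L)$ with $x:=s/M$. Let
\[
k_i:=|\Gamma\cap B_i|,\qquad X_i:=(1+x)^{k_i}-1.
\]
By invariance, $k_i/M\to m$ and $X_i\to X$ in probability as $L\to\infty$. We work on the event that the hulls of the $B_i$ are disjoint, whose probability tends to $1$.

A finite interface $\gamma$ then meets at most one $B_i$, so all the fractions in~\eqref{eq:w} equal $1$. If $\gamma$ has $k(\gamma)$ marked corners, then
\[
\frac{w(\gamma)}2=\frac{1+(1+x)^{k(\gamma)}}2=(1+x)^{k(\gamma)/2}\cosh\Big(\frac{k(\gamma)}2\log(1+x)\Big).
\]
The product of the hyperbolic cosines over all finite $\gamma$ lies between $1$ and $\exp(s^2\sum_\gamma k(\gamma)^2/M^2)$. Moreover,
\[
\frac1{M^2}\sum_{\gamma\text{ finite}}k(\gamma)^2\leq\frac1M\sum_{c\text{ marked}}\min\Big(\frac{|\gamma_c|}M,1\Big)\1_{|\gamma_c|<\infty},
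\]
where $\gamma_c$ is the interface through $c$. The right side has expectation tending to $0$, by invariance and dominated convergence. The finite interfaces carry $3M-k_1-k_2-k_3$ marked corners in total. Therefore, in probability,
\begin{equation}\label{eq:finite}
(1+x)^{-3M/2}\prod_{\gamma\text{ finite}}\frac{w(\gamma)}2\longrightarrow e^{-3sm/2}.
\end{equation}

For $\Gamma$, sort the sets $C$ in~\eqref{eq:w} according to which of the $B_i$ they meet. The cuts in any one $B_i$ are consecutive along $\Gamma$, so only the transitions between different boxes contribute a fraction other than $1$. This gives
\begin{equation}\label{eq:Gamma}
w(\Gamma)=2+\sum_iX_i+\sum_{i<j}X_iX_j\,\rho_{ij}+X_1X_2X_3\,\tau_{\eps(z)},
\end{equation}
where
\[
\rho_{ij}:=\frac{(b_i+a_j)(b_j+a_i)}{(a_i+b_i)(a_j+b_j)}.
\]
The last term of~\eqref{eq:Gamma} is zero when $\eps(z)=0$. If $\Gamma$ does not exist, the right side equals $2$, so the formula for the product over all interfaces is unchanged.

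By~\eqref{eq:bound}, the product over all interfaces is at most $e^{3Ks}$ in modulus, and $K$ is bounded on compact subsets of $\H^6$. Combining~\eqref{eq:balance}, \eqref{eq:finite} and~\eqref{eq:Gamma}, we see that $2(1+x)^{-3M/2}\Phi$ converges locally uniformly to
\[
\Psi_s:=\E\Big[e^{-3sm/2}\Big(2+3X+X^2\sum_{i<j}\rho_{ij}\Big)\Big]+\E[W]\cdot\frac{\tau_++\tau_-}2 .
\]
This function is positive for positive $a$ and $b$, so it is stable.

\smallskip
\emph{Step 3: the limit $s\to\infty$.}
Let $Y_s:=\E[e^{3sm/2}]$. Since $\nu(m>0)>0$, we have $Y_s\to\infty$. By Jensen's inequality,
\[
\E\big[e^{-3sm/2}(1+X+X^2)\big]\leq3\,\E[e^{sm/2}]\leq3\,Y_s^{1/3}.
\]
On the other hand, $X\geq e^{sm}/2$ whenever $e^{sm}\geq2$, so $\E[W]\geq Y_s/8-1$. Hence $\Psi_s/\E[W]$ converges locally uniformly to $(\tau_++\tau_-)/2$. This limit is not identically zero, so it is stable. This contradicts Lemma~\ref{lem:hexagon}.
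\end{proof}

\section{The four-state Potts model: proof of Theorem~\ref{thm:four}}\label{sec:four}

We draw two conclusions about torus limits, and then show that they are incompatible with a first-order transition.

\begin{lemma}\label{lem:mixture}
Every torus limit $\nu$ is a convex combination of $\phi^0$ and $\phi^1$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:noncoex} and Lemma~\ref{lem:torus}, almost surely there is no infinite open cluster or no infinite dual cluster. Both are tail events, and conditioning on a tail event preserves~\eqref{eq:gibbs}.

Suppose that there is no infinite open cluster, and reveal all clusters that meet the complement of a large box. The configuration on the set $D$ of remaining vertices has law $\phi^0_D\preceq\phi^0$. With probability tending to $1$ as the box grows, $D$ contains any given finite set. So the conditioned measure is dominated by $\phi^0$, and equals it by~\ref{P:order}.

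Suppose that there is no infinite dual cluster, and reveal the outermost open circuit around a given finite set within a large box. Such a circuit exists with probability tending to $1$, and the measure inside it is wired. So the conditioned measure dominates $\phi^1$, and equals it by~\ref{P:order}.
\end{proof}

\begin{lemma}\label{lem:factor}
For every torus limit $\nu$ and every edge $e$,
\[
\nu(A_e\cap A_{e+z})-\nu(A_e)^2\longrightarrow0\qquad\text{as }|z|\to\infty,\ z\in\Z^2 .
\]
\end{lemma}

\begin{proof}
Take any sequence $z\to\infty$ along which the four limits
\[
p_{ij}:=\lim\nu\big(\1_{A_e}=i,\ \1_{A_{e+z}}=j\big),\qquad i,j\in\{0,1\},
\]
exist. The covariance in the statement converges to $\det(p_{ij})$. We show that this determinant is zero.

Let $f:=e+z$. In the medial graph of a large torus, place a vertex of degree two on each corner and remove the midpoints of $e$ and $f$. This gives a network with eight legs, with variables $u\in\H^4$ at $e$ and $u'\in\H^4$ at $f$. The states of the other edges determine a pairing $\pi$ of the legs. Let
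\[
g(\pi):=\sum_{\omega_e,\omega_f}x_e^{\omega_e}x_f^{\omega_f}\,2^{\#\{\text{interfaces through the midpoint of }e\text{ or }f\}}.
\]
It is bounded away from $0$ and $\infty$. The polynomial of the network, divided by $Z_{N,v}$, is
\begin{equation}\label{eq:two-holes}
\psi_{N,v}\Big[\frac1{g(\pi)}\prod_{hh'\in\pi}(u_h+u_{h'})\Big],
\end{equation}
where the product runs over all four arcs, with the variables $u'$ used for the legs at $f$. It is stable by Lemma~\ref{lem:LY}.

Consider the local event that the four strands leaving $e$ return to $e$ within distance $|z|/3$, and that the same holds at $f$. By Proposition~\ref{prop:noncoex}, its $\nu$-probability tends to $1$ as $|z|\to\infty$. On this event, as in the proof of Lemma~\ref{lem:torus}, the product in~\eqref{eq:two-holes} equals $P_i(u)P_j(u')$. Here $P_0,P_1$ are given by~\eqref{eq:P}, $i=\1_{A_e}$ and $j=\1_{A_f}$. Moreover, $g(\pi)=g_ig_j$ with $g_0:=4+2x_e$ and $g_1:=2+4x_e$.

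Let the size of the torus tend to infinity, and then let $z\to\infty$. Along a diagonal sequence, the polynomials~\eqref{eq:two-holes} converge to
\[
\sum_{i,j}c_{ij}P_i(u)P_j(u'),\qquad c_{ij}:=\frac{p_{ij}}{g_ig_j}.
\]
This polynomial is not zero, so it is stable.

For $u=(\alpha,\alpha,\alpha^{-1},\alpha^{-1})$ with $\alpha\in\H$, we have $P_1/P_0=(\alpha^2+2+\alpha^{-2})/4$. Since $\alpha^2$ ranges over $\C\setminus(-\infty,0]$, this ratio takes every non-real value. Consequently,
\[
c_{00}+c_{10}t+c_{01}t'+c_{11}tt'\neq0\qquad\text{for all }t,t'\in\C\setminus\R .
\]
If $\det(c_{ij})\neq0$, then the zeros of the left side form the graph of a real M\"obius transformation $t\mapsto t'$. Such a map sends non-real numbers to non-real numbers, which is a contradiction. Hence $\det(c_{ij})=0$, and so $\det(p_{ij})=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Suppose that $\phi^0\neq\phi^1$. By~\ref{P:order}, there is an edge $e$ with $\phi^0(\omega_e=1)<\phi^1(\omega_e=1)$. Let $r$ be the average of these two numbers.

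For $\lambda<1$, every torus limit with weights $\lambda v$ is dominated by $\phi^1_\lambda\preceq\phi^0$, by Lemma~\ref{lem:torus}, \ref{P:order} and~\ref{P:convex}. Hence $\psi_{N,\lambda v}(\omega_e=1)<r$ for all large $N$. In the same way, for $\lambda>1$ this probability exceeds $r$ for all large $N$. By continuity in $\lambda$, there are $\lambda_N\to1$ such that $\psi_{N,\lambda_Nv}(\omega_e=1)=r$ for all large $N$.

Let $\nu$ be a subsequential limit of these measures. It is a torus limit with weights $v$, and $\nu(\omega_e=1)=r$. By Lemma~\ref{lem:mixture},
\[
\nu=\tfrac12\big(\phi^0+\phi^1\big).
\]
Set $\theta_i:=\phi^i(A_e)$. Both $\phi^0$ and $\phi^1$ satisfy~\eqref{eq:gibbs}, so $\theta_0<\theta_1$. The event $A_e$ is increasing, and both measures are invariant and positively associated. Therefore, for every $z\in\Z^2$,
\[
\nu(A_e\cap A_{e+z})-\nu(A_e)^2\geq\frac{\theta_0^2+\theta_1^2}2-\Big(\frac{\theta_0+\theta_1}2\Big)^2=\frac{(\theta_1-\theta_0)^2}4>0 .
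\]
This contradicts Lemma~\ref{lem:factor}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:potts}]
We use the Edwards--Sokal coupling~\cite{ES88} with $v_e=e^{\beta J_e}-1$; see~\cite[Chapter~4]{Gri06}. The free energy is convex in $\beta$. Its left and right derivatives are given by the same linear expression in the edge probabilities of $\phi^0$ and $\phi^1$, respectively. They agree by Theorem~\ref{thm:four}, and a differentiable convex function is continuously differentiable.

The free state is obtained by giving every cluster of $\phi^0$ an independent uniform spin. A monochromatic state is obtained in the same way from $\phi^1$, except that the infinite cluster receives a prescribed spin. Since $\phi^0=\phi^1$ and there is at most one infinite cluster, the free state is the average of the four monochromatic ones.

Finally, suppose that the free state has no long-range order. By~\ref{P:BK} and positive association, $\phi^0$ has no infinite cluster. The same is then true of $\phi^1$, which implies that the Gibbs state is unique~\cite{ACCN88}.
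\end{proof}

\end{document}
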